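\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\allowdisplaybreaks

\begin{document}

\title[Convergence for dual fractional parabolic equations]{Convergence to one-dimensional steady states for dual fractional parabolic equations in a half space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study bounded nonnegative solutions of
$$\partial_t^\alpha u+(-\Delta)^su=f(u)\ \ \text{for } x_1>0,\qquad u=0\ \ \text{for } x_1\le 0,$$
where $0<\alpha\le1$, $0<s<1$, and $f$ is any locally Lipschitz function with $f(0)\ge0$. We prove that in every dimension, and whatever the initial data, such a solution converges locally uniformly as $t\to+\infty$ to a steady state depending only on $x_1$. We also prove that every bounded nonnegative entire solution is either one of these steady states or a connection from a lower one to a higher one. Special cases are the one-dimensional symmetry conjectured by Barrios, Del Pezzo, Garc\'ia-Meli\'an and Quaas (for $f(0)\ge 0$) and a Liouville theorem for $f(u)=u^p$ with any $p>1$.

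The main step is the estimate $|\nabla_{x'}u|\le C(1+x_1)\,\partial_{x_1}u$ for entire solutions. It is obtained by writing the fractional Laplacian as a mixture of Gaussian averages and commuting each average with an exponential weight.

\smallskip
Mathematics Subject Classification (2020): 35R11; 35B40; 35B08; 35B53; 35K58.

Keywords: dual fractional parabolic equations; convergence to equilibrium; entire solutions; averaging effects; moving planes; one-dimensional symmetry.
\end{abstract}

\maketitle

\section{Introduction}

By a classical theorem of Zelenyak \cite{Ze} and Matano \cite{Mat}, a bounded solution of a scalar reaction-diffusion equation on a bounded interval converges to an equilibrium. On unbounded domains the energy may be infinite, and this conclusion is lost even in the locally uniform topology. Pol\'a\v{c}ik \cite{Po} found bounded solutions of $u_t=u_{xx}+f(u)$ on the line with limit profiles that are not steady states. We show that for nonlocal diffusion, with or without memory, a flat Dirichlet boundary restores convergence in every dimension.

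Write $x=(x_1,x')$ and $\R^n_+=\{x_1>0\}$. Our problem is
\begin{equation}\label{P}
\begin{cases}
\partial_t^\alpha u+(-\Delta)^su=f(u)&\text{in }\R^n_+\times I,\\
u=0&\text{in }(\R^n\setminus\R^n_+)\times\R,
\end{cases}
\end{equation}
where $I=(0,\infty)$ or $I=\R$. Throughout the paper,
$$n\ge1,\qquad 0<\alpha\le1,\qquad 0<s<1,\qquad f\in \operatorname{Lip}_{\rm loc}([0,\infty)),\qquad f(0)\ge0 .$$
Here $\partial_t^1=\partial_t$, while for $\alpha<1$ we use the Marchaud derivative
$$\partial_t^\alpha u(x,t)=C_\alpha\int_{-\infty}^t\frac{u(x,t)-u(x,\tau)}{(t-\tau)^{1+\alpha}}\,d\tau,\qquad C_\alpha=\frac{\alpha}{\Gamma(1-\alpha)} .$$
The fractional Laplacian is
$$(-\Delta)^su(x,t)=P.V.\int_{\R^n}\big(u(x,t)-u(y,t)\big)K(x-y)\,dy,\qquad K(y)=C_{n,s}|y|^{-n-2s}.$$
Such equations describe random walks with long waiting times and long jumps \cite{MK}. For their regularity theory see \cite{ACV}.

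The shape of solutions of \eqref{P} with $I=\R$ has been studied by the direct method of moving planes \cite{CLL}. For $\alpha=1$, Chen and Wu \cite{CW} proved that bounded positive solutions increase in $x_1$ if $f\in C^1$, $f(0)=0$ and $f'(0)\le0$. Chen and Ma \cite{CM} proved monotonicity for $\alpha<1$. They assume that $f\in C^1$, $f(0)\ge0$, $f'(0)\le 0$ and $f'$ is bounded above, and that $u$ is uniformly continuous in $x$ and grows at most like $|x|^\gamma$ with $\gamma<2s$.

Monotonicity is the first step towards a classification, and the usual second step meets an obstacle. If $u$ is bounded and increasing, its limit as $x_1\to\infty$ solves the equation in $\R^{n-1}\times\R$, where there can be many solutions. For example, if $n-1>2s$ and $f(u)=u^{\frac{n-1+2s}{n-1-2s}}$, a multiple of $(1+|x'|^2)^{-(n-1-2s)/2}$ is one. Liouville theorems in one dimension less therefore need restrictions on $f$ or on $n$.

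This obstacle is already present for steady states. Berestycki, Caffarelli and Nirenberg \cite{BCN} conjectured that bounded positive solutions of $-\Delta u=f(u)$ in a half space with zero boundary values are one-dimensional. Proofs were given very recently by Qian, Wang and Wei \cite{QWW} and by Huang, Zhou and Zou \cite{HZZ}. The fractional conjecture was stated by Barrios, Del Pezzo, Garc\'ia-Meli\'an and Quaas \cite{BDGQ}, who proved it when $f(\sup u)=0$. Berestycki, Graham, Wei and Wu \cite{BGWW} recently settled the nondegenerate bistable and field-type cases by classifying stable solutions. For the evolution problem with $\alpha=s=1$, Berestycki and Graham \cite{BG} analysed spreading and traveling waves for monostable, ignition and bistable reactions. We have not found in the literature a convergence theorem for general $f$ and general data.

We now fix the notation. A \emph{solution} of \eqref{P} is a bounded, nonnegative, measurable function on $\R^n\times\R$ which vanishes for $x_1\le0$, is continuous on $\R^n\times I$, and satisfies the equation in the sense of distributions. It is called \emph{entire} if $I=\R$. When $I=(0,\infty)$, the values for $t\le0$ form an arbitrary bounded history. A history independent of $t$ gives the usual initial value problem with the Caputo derivative.

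We let $\Lambda\ge1$ be a Lipschitz constant of $f$ on $[0,\sup u]$. Unless stated otherwise, $c$, $C$ and the constants in $\asymp$ are positive and depend only on $n,s,\alpha,\Lambda$. Put
$$\delta(x)=\min\{x_1^+,1\}^s,\qquad \omega(x)=(1+|x|^2)^{-\frac{n+2s}2},\qquad \A w(x,t)=\int_{\R^n}\omega(x-y)w(y,t)\,dy .$$
Finally, let $F(\ell)=\int_0^\ell f$ and
$$\Z=\{\rho\ge0:\ f(\rho)=0\ \text{ and }\ F(\ell)<F(\rho)\text{ for all }0\le\ell<\rho\}.$$
By \cite[Theorem 1.1 and Proposition 1.1]{BDGQ}, for each positive $\rho\in\Z$ there is exactly one positive steady state $\phi_\rho=\phi_\rho(x_1)$ with supremum $\rho$. It is increasing, and there are no other bounded positive steady states depending only on $x_1$. We set $\phi_0=0$. Note that $0\in\Z$ exactly when $f(0)=0$.

Our first theorem compares an entire solution with its own average at the same time.

\begin{theorem}[Averaging effects]\label{T1}
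Let $u$ be an entire solution and $\Phi=\A u+f(0)$. Then $u\asymp\delta\,\Phi$ in $\R^n\times\R$.
\end{theorem}

The term ``averaging effects'' comes from \cite{CM}, where it refers to lower bounds by positive constants. Theorem \ref{T1} is two-sided and remains useful where $u$ is very small. This removes the need for a condition on $f'(0)$. For the fractional heat equation, same-time estimates of this kind are familiar \cite{BSV}. For $\alpha<1$ the local parabolic Harnack inequality fails in general \cite{DKSZ}, and we use that $u$ solves the equation during the whole past.

The next theorem enlarges the single direction of monotonicity to a cone of directions.

\begin{theorem}[Monotonicity in a cone of directions]\label{T2}
Every entire solution is continuously differentiable in $x$ in $\R^n_+$ and satisfies
\begin{equation}\label{cone}
|\nabla_{x'}u|\le C(1+x_1)\,\partial_{x_1}u .
\end{equation}
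Moreover, $\partial_{x_1}u>0$ wherever $u>0$.
\end{theorem}

Since $\int^\infty dx_1/(1+x_1)$ diverges, the cone closes slowly enough to force the limit of $u$ as $x_1\to\infty$ to be independent of $x'$. This removes the obstacle described above.

To prove \eqref{cone} we compare $\partial_{x_1}u$ with a tangential derivative multiplied by a weight depending on $x_1$. The idea is in the spirit of Korevaar's gradient estimate \cite{Ko}, and it is an infinitesimal counterpart of the height-dependent sliding used for the Laplacian in \cite{QWW}. The new difficulty is the commutator of the weight with $(-\Delta)^s$, which involves all length scales. We compute it exactly on each Gaussian component of $K$ and show that the resulting errors are absorbed by positive terms at larger scales.

Our main results follow.

\begin{theorem}[Convergence]\label{T3}
Let $u$ be a solution of \eqref{P} with $I=(0,\infty)$. Then there is $\rho\in\Z$ such that
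$$u(x,t)\longrightarrow\phi_\rho(x_1)\quad\text{as }t\to+\infty,\ \text{ locally uniformly in }\R^n .$$
\end{theorem}

\begin{theorem}[Entire solutions]\label{T4}
Let $u$ be an entire solution. Then there are $\rho_-\le\rho_+$ in $\Z$, with $\rho_+=\sup u$, such that $\phi_{\rho_-}\le u\le\phi_{\rho_+}$ and
$$u(\cdot,t)\longrightarrow\phi_{\rho_\pm}\quad\text{as }t\to\pm\infty,\ \text{ locally uniformly in }\R^n .$$
Conversely, any two consecutive elements $\rho_-<\rho_+$ of $\Z$ are connected in this way by an entire solution.
\end{theorem}

Computing $\Z$ is elementary, and we obtain at once the following.

\begin{corollary}
\begin{enumerate}
\item[(i)] Every time-periodic entire solution, and in particular every bounded nonnegative steady state, is one of the $\phi_\rho$. Thus the conjecture of \cite{BDGQ} holds whenever $f(0)\ge0$.
\item[(ii)] A nonzero entire solution exists if and only if $\Z$ contains a positive number. If $f(u)=u^p$ with any $p>1$, there is none, and every bounded nonnegative solution for $t>0$ tends to zero locally uniformly.
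\item[(iii)] If $f(u)=u(1-u)(u-\theta)$ with $0<\theta<\frac12$, every solution tends to $0$ or to $\phi_1$. There is no third, threshold, behaviour.
\end{enumerate}
\end{corollary}

\begin{remark}
The zeros of $f$ may be degenerate, balanced or non-isolated, and the data need no decay, symmetry or monotonicity. The theorems appear to be new also for $\alpha=1$. Unlike \cite{CM}, we consider only bounded solutions. The case $s=1$ is not covered, because the proofs use the algebraic tail of $K$. We do not claim that the connecting orbits in Theorem \ref{T4} are one-dimensional.
\end{remark}

Section \ref{S2} contains the maximum principles, and Section \ref{S3} the averaging effects. Theorem \ref{T2} is proved in Section \ref{S4}, and Theorems \ref{T3} and \ref{T4} in Section \ref{S5}. Two linear estimates are placed in the Appendix.

\section{Maximum principles}\label{S2}

Write $z=(x,t)$ and $L=\partial_t^\alpha+(-\Delta)^s$. Let $L'$ be any operator obtained from $L$ by replacing $K$ with an even kernel $K'$ such that $0\le K'\le K$. Call a function \emph{admissible} if it is lower semicontinuous and bounded below on $\R^{n+1}$, and its integrals over unit balls are uniformly bounded. For such $w$, $L'w$ is a distribution.

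All differential inequalities are understood in the sense of distributions. The following standard fact allows us to evaluate them at extremum points.

\begin{lemma}\label{touch}
Let $w$ be admissible. Suppose that, near $z_0$, the functions $w$ and $h$ are continuous and $L'w\ge h$. Let $\psi$ be smooth, with $\psi(z_0)=w(z_0)$ and $\psi\le w$ in a small ball $B$ centered at $z_0$. Then the function $\tilde w$, equal to $\psi$ in $B$ and to $w$ elsewhere, satisfies $L'\tilde w(z_0)\ge h(z_0)$.
\end{lemma}

\begin{proof}
Subtracting a small multiple of $|z-z_0|^4$ from $\psi$, we may assume that the contact is strict. The mollifications satisfy $L'w_\eps\ge h_\eps$ pointwise near $z_0$, and $w_\eps-\psi$ has minima over $B$ at points $z_\eps\to z_0$. In $L'w_\eps(z_\eps)$, bound the contribution of $B$ from above by that of $\psi$, and apply Fatou's lemma to the rest.
\end{proof}

\begin{theorem}[Maximum principle]\label{MP}
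Let $w$ be admissible, with $w^-$ continuous. If $L'w\ge c|w|$ in $\{w<0\}$ for some $c>0$, then $w\ge0$.
\end{theorem}

\begin{proof}
Let $\chi(z)=(1+|z|^2)^{\beta/2}$ with $0<\beta<\min\{\alpha,2s\}$. Then $L'\chi$ is bounded. Suppose that $\inf w<0$. For small $\eps$, the function $w+\eps\chi$ attains its minimum at a point $z_\eps$, and $w(z_\eps)\to\inf w$. Lemma \ref{touch} gives $c|w(z_\eps)|\le-\eps L'\chi(z_\eps)\le C\eps$, a contradiction.
\end{proof}

For $\lambda>0$ put $\Sigma_\lambda=\{x_1<\lambda\}$ and $x^\lambda=(2\lambda-x_1,x')$. The next result is a version of the narrow region principle of \cite{CLL,CM}.

\begin{theorem}[Maximum principle for antisymmetric functions]\label{MPA}
There is $c_0=c_0(n,s)>0$ with the following property. Let $w$ be bounded and continuous, with $w(x^\lambda,t)=-w(x,t)$. If
$$Lw\ge\big(1-c_0(\lambda-x_1)^{-2s}\big)|w|\quad\text{in }\{w<0\}\cap(\Sigma_\lambda\times\R),$$
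then $w\ge0$ in $\Sigma_\lambda\times\R$.
\end{theorem}

\begin{proof}
Define $c_0$ by $\int_{\Sigma_\lambda}K(x-y^\lambda)\,dy=c_0d^{-2s}$, where $d=\lambda-x_1>0$. Take $\chi$ as above, but centered on the plane $x_1=\lambda$. If the conclusion fails, let $(x,t)$ minimize $w+\eps\chi$ over $\Sigma_\lambda\times\R$. Omitting $t$, antisymmetry gives
$$(-\Delta)^sw(x)=P.V.\int_{\Sigma_\lambda}\big(w(x)-w(y)\big)\big(K(x-y)-K(x-y^\lambda)\big)dy+2c_0d^{-2s}w(x).$$
The kernel is positive, and $w(x)-w(y)\le\eps(\chi(y)-\chi(x))$. Since $\chi$ is even about the plane, the integral is at most
$$\eps\,|(-\Delta)^s\chi(x)|+2\eps\int_{|y-x|>d}|\chi(y)-\chi(x)|K(x-y)\,dy\le C\eps(1+d^{-2s}).$$
Also $\partial_t^\alpha w\le C\eps$ at this point. By Lemma \ref{touch}, $(1+c_0d^{-2s})|w(x,t)|\le C\eps(1+d^{-2s})$. This is impossible, because $w(x,t)$ tends to the negative infimum of $w$ on $\Sigma_\lambda\times\R$ as $\eps\to0$.
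\end{proof}

\section{Averaging effects}\label{S3}

We separate time from space by subordination. Let $X_r$ be the isotropic $2s$-stable process, and let $S_r$ be an independent $\alpha$-stable subordinator, with $S_r=r$ if $\alpha=1$. Then $-L$ generates the process $(x+X_r,t-S_r)$. Let $p_r$ and $p_r^+$ be the heat kernels of $(-\Delta)^s$ in $\R^n$ and in $\R^n_+$, the latter with zero exterior condition. We use the same symbols for the integral operators, and put
$$Q_rw(x,t)=\mathbb E\,w(x,t-S_r),\qquad P_r=p^+_rQ_r .$$
The semigroup $Q_r$ preserves positivity and commutes with all operations in $x$.

By \cite{BoG,CT}, for all $r>0$ and $x,y\in\R^n_+$,
$$p_r^+(x,y)\asymp\min\Big\{1,\frac{x_1^s}{\sqrt r}\Big\}\min\Big\{1,\frac{y_1^s}{\sqrt r}\Big\}\frac{r}{(r^{1/2s}+|x-y|)^{n+2s}} .$$
We need three consequences. For $r$ in a compact subset of $(0,\infty)$,
\begin{equation}\label{hk1}
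p_r^+(x,y)\asymp\delta(x)\delta(y)\,\omega(x-y),\qquad \int_0^rp_\theta^+1\,d\theta\asymp\delta ,
\end{equation}
and for $0<r\le2$,
\begin{equation}\label{hk2}
\int_{B_1(y)}p_r^+(x,y)\,dx\ge c\,\delta(y).
\end{equation}

Let $w$ be bounded and continuous, with $w\ge0$ for $x_1\le0$. Let $\mu\in\R$, and suppose that $h=(L+\mu)w$ is bounded in $\R^n_+\times\R$. Then
\begin{equation}\label{dyn}
w\ge e^{-\mu r}P_rw+\int_0^re^{-\mu\theta}P_\theta h\,d\theta\quad\text{in }\R^n_+\times\R,
\end{equation}
with equality if $w=0$ for $x_1\le0$. This is Dynkin's formula. One applies it to mollifications of $w$, stopping on leaving $\{x_1>\eps\}$, and passes to the limit. The integral term converges because the occupation measure of the process is absolutely continuous.

By \eqref{hk1} and \eqref{dyn}, a continuous function $w$ that vanishes for $x_1\le0$ and satisfies $|w|+|Lw|\le1$ in $\R^n_+\times\R$ obeys $|w|\le C\delta$. Together with Lemma \ref{int}(iii), this shows that
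\begin{equation}\label{equi}
\text{all such functions are uniformly equicontinuous on }\R^{n+1}.
\end{equation}

\begin{proof}[\bf Proof of Theorem \ref{T1}]
We have $(L-\Lambda)u\le f(0)\le(L+\Lambda)u$. Apply \eqref{dyn} with $\mu=\pm\Lambda$ and use \eqref{hk1}. For $0\le r\le1$ this gives
$$u\asymp P_{2-r}u+f(0)\delta\asymp\delta\,\big(\A(\delta\,Q_{2-r}u)+f(0)\big).$$
Now apply $Q_r$. We find $Q_ru\asymp\delta\,\Phi_0$, where $\Phi_0=\A(\delta\,Q_2u)+f(0)$ does not depend on $r$. In particular $Q_ru\asymp u$ for $r\le1$, and by iteration
\begin{equation}\label{Qu}
Q_ru\asymp u\qquad(0\le r\le2).
\end{equation}
Hence $\Phi_0\le C\Phi$. Since $\omega*\omega\le C\omega$, we also have $\A u\le C\A\Phi_0\le C\Phi_0$. Thus $\Phi_0\asymp\Phi$.
\end{proof}

From the form of $\omega$,
\begin{equation}\label{slow}
\Phi(y,t)\le C(1+|x-y|)^{n+2s}\,\Phi(x,t).
\end{equation}
Fix once and for all an exponent $\gamma$ with $(2s-1)^+<\gamma<\min\{1,2s\}$. Lemma \ref{int}(i), \eqref{Qu} and Theorem \ref{T1} yield
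\begin{equation}\label{holu}
\|u(\cdot,t)\|_{C^\gamma(B_\varrho(x))}\le C_\varrho\,\Phi(x,t)\qquad\text{if }x_1\ge2\varrho .
\end{equation}

Put $w_\lambda(x,t)=u(x^\lambda,t)-u(x,t)$. Then $|Lw_\lambda|\le\Lambda|w_\lambda|$ for $0<x_1<\lambda$, and $w_\lambda\ge0$ for $x_1\le0$. The barrier in the next proof is that of \cite[Theorem 1.3]{CM}, with an amplitude that follows the solution in time.

\begin{lemma}[Averaging effects for antisymmetric functions]\label{AEA}
Let $u$ be an entire solution with $w_\lambda\ge0$ in $\Sigma_\lambda\times\R$, and let $\varrho>0$. Then $w_\lambda\ge c\,\Phi$ for $2\varrho\le x_1\le\lambda-2\varrho$, where $c>0$ depends also on $\lambda$ and $\varrho$.
\end{lemma}

\begin{proof}
Fix $x^0$ in this slab. Let $B=B_\varrho(x^0)$ and $D=B_1((-2,(x^0)'))$. Choose cut-off functions $\zeta\in C_0^\infty(B)$ and $\zeta_0\in C_0^\infty(D)$ with values in $[0,1]$, equal to $1$ at the centers, and of fixed shapes. Set $\Psi(t)=\int\zeta u\,dx$. By Theorem \ref{T1}, $\Psi\asymp\Phi(x^0,\cdot)$ and
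$$|\partial_t^\alpha\Psi|=\Big|\int\big(\zeta f(u)-u\,(-\Delta)^s\zeta\big)dx\Big|\le C\Psi .$$
Let $\underline w$ be the antisymmetric function that equals $\zeta_0w_\lambda+\eps\zeta\Psi$ in $\Sigma_\lambda\times\R$. On $D$ we have $w_\lambda(y,t)=u(y^\lambda,t)\ge c\Psi(t)$. Hence, in $B\times\R$,
$$(L+\Lambda+1)\underline w\le C\eps\Psi-\int_D\zeta_0w_\lambda\big(K(x-y)-K(x-y^\lambda)\big)dy\le(C\eps-c)\Psi\le0$$
for $\eps=c/C$. There we also have $(L+\Lambda+1)w_\lambda\ge0$. Within $\Sigma_\lambda\times\R$, the function $W=w_\lambda-\underline w$ can be negative only in $B\times\R$, and it satisfies $LW\ge|W|$ where it is negative. Theorem \ref{MPA} gives $W\ge0$, so $w_\lambda(x^0,t)\ge\eps\Psi(t)$.
\end{proof}

\section{Monotonicity in a half space}\label{S4}

The proof of Theorem \ref{T2} has four steps. We first move planes to get $\partial_{x_1}u\ge0$. We then prove \eqref{cone} with a large power of $1+x_1$. In the third step we estimate the commutator of $L$ with an exponential weight. The last step uses this estimate to lower the power to one.

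\begin{proof}[\bf Proof of Theorem \ref{T2}]\

\noindent\textbf{Step 1.} \emph{The function $u$ is nondecreasing in $x_1$.}

Define $l>0$ by $c_0l^{-2s}=\Lambda+1$. By Theorem \ref{MPA},
\begin{equation}\label{narrow}
w_\lambda\ge0\text{ for }x_1\le\lambda-l\quad\Longrightarrow\quad w_\lambda\ge0\text{ in }\Sigma_\lambda\times\R .
\end{equation}
So $\lambda_0=\sup\{\lambda:\ w_\mu\ge0\text{ in }\Sigma_\mu\times\R\text{ for all }0<\mu\le\lambda\}$ is at least $l$. Suppose that $\lambda_0<\infty$. By continuity, $w_{\lambda_0}\ge0$ in $\Sigma_{\lambda_0}\times\R$.

Let $\lambda_0\le\lambda\le\lambda_0+l/2$ and $0<x_1\le l/2$. By Theorem \ref{T1} and \eqref{slow}, $u(x^\lambda,t)\ge c\Phi(x,t)$ and $u(x,t)\le Cx_1^s\Phi(x,t)$, with constants depending also on $\lambda_0$. We can therefore fix $0<\varrho\le l/4$ such that $w_\lambda\ge0$ for $x_1\le2\varrho$ and all these $\lambda$.

For $2\varrho\le x_1\le\lambda_0-2\varrho$, Lemma \ref{AEA} and \eqref{holu} give
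$$w_\lambda\ge w_{\lambda_0}-C(\lambda-\lambda_0)^\gamma\Phi\ge\big(c-C(\lambda-\lambda_0)^\gamma\big)\Phi\ge0$$
if $\lambda-\lambda_0$ is small. Then \eqref{narrow} contradicts the definition of $\lambda_0$. Hence $\lambda_0=\infty$.

\medskip
\noindent\textbf{Step 2.} \emph{The derivatives $v=\partial_{x_1}u$ and $\nabla_{x'}u$ exist and are continuous in $\R^n_+\times\R$. Extending them by zero, we have}
\begin{gather}
|\nabla_{x'}u|\le Cu,\qquad u\le C(1+x_1)^{2n+4s}\,v\qquad\text{in }\R^n_+\times\R,\label{rough}\\
\|v(\cdot,t)\|_{C^\gamma(B_2(x))}\le C\A v(x,t)\qquad\text{if }x_1>8.\label{holv}
\end{gather}

Let $0<|\xi|\le1$ with $\xi_1=0$, and put $D_\xi u=u(\cdot+\xi,\cdot)-u$. By Theorem \ref{T1} there is a least $A<\infty$ with $|D_\xi u|\le A|\xi|u$. Fix $r\in(0,1]$ with $\Lambda re^{\Lambda r}=\frac12$. From \eqref{dyn} we have $P_\theta u\le e^{\Lambda\theta}u$ and
$$D_\xi u=D_\xi P_ru+\int_0^rP_\theta D_\xi f(u)\,d\theta .$$
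By Lemma \ref{hor}, the first term is at most $C|\xi|P_ru\le C|\xi|u$ in absolute value. The second is at most $\frac12A|\xi|u$. Hence $A\le C$. The quotients $D_\xi u/|\xi|$ are then equicontinuous by \eqref{equi}. So $\nabla_{x'}u$ exists, is continuous on $\R^{n+1}$, and satisfies the first inequality in \eqref{rough}.

Next let $v_\eps=(u(\cdot+\eps e_1,\cdot)-u)/\eps\ge0$. Then $|Lv_\eps|\le\Lambda v_\eps$ in $\R^n_+\times\R$. Also $\A v_\eps\le C\sup u$, because $\int_\R v_\eps\,dx_1\le\sup u$. By Lemma \ref{int}(ii) and (iii), the $v_\eps$ are locally bounded and equicontinuous in $\R^n_+\times\R$. So $v$ exists and is continuous there.

Since $u$ is monotone and continuous across $x_1=0$, the extended function $v$ is admissible and is the distributional derivative of $u$ in all of $\R^{n+1}$. Moving the difference quotient onto $\omega$ shows that $\A v_\eps\to\A v$ uniformly. Passing to the limit in Lemma \ref{int}(ii) and in \eqref{dyn}, we obtain
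\begin{equation}\label{pre}
\|v(\cdot,t)\|_{C^\gamma(B_2(x))}\le C\sup_{0\le r\le2}\A Q_rv(x,t)\quad(x_1>8),\qquad v\ge e^{-\Lambda r}P_rv .
\end{equation}

By Theorem \ref{T1} there is $a\in(0,1)$ with $u(a,x',t)\le\frac12u(1,x',t)$ for all $(x',t)$. This says that $\int_0^av\,dx_1\le\int_a^1v\,dx_1$. Therefore
\begin{equation}\label{layer}
\A Q_rv\le C\A(\delta\,Q_rv)\qquad(r\ge0).
\end{equation}
For $0<r\le2$, the second inequality in \eqref{pre}, \eqref{hk2} and \eqref{layer} give
$$\A v\ge c\,\A p_r^+Q_rv\ge c\,\A(\delta\,Q_rv)\ge c\,\A Q_rv .$$
This proves \eqref{holv}. Finally, by \eqref{hk1}, \eqref{layer}, \eqref{Qu}, Theorem \ref{T1} and \eqref{slow},
\begin{align*}
v(x,t)&\ge c\,\delta(x)\,\A Q_1v(x,t)\ge\frac{c\,\delta(x)}{(1+x_1)^{n+2s}}\int_{|y'-x'|<1}Q_1u(1,y',t)\,dy'\\
&\ge\frac{c\,\delta(x)\,\Phi((1,x'),t)}{(1+x_1)^{n+2s}}\ge\frac{c\,u(x,t)}{(1+x_1)^{2n+4s}} .
\end{align*}
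For $n=1$ the integral in $y'$ is omitted. This completes \eqref{rough}, which also gives the last assertion of the theorem. From now on $n\ge2$.

\medskip
\noindent\textbf{Step 3.} \emph{The commutator.}

Fix a unit vector $e\perp e_1$ and write $u_e=e\cdot\nabla u$. By the chain rule for Lipschitz functions,
$$Lv=Vv,\qquad Lu_e=Vu_e\qquad\text{in }\R^n_+\times\R,$$
with the same potential $V=f'(u)$, which we set to zero where $f$ is not differentiable. Thus $|V|\le\Lambda$. For $R\ge1$ and $\kappa>0$ put
$$\Theta(x)=\kappa\,e^{-x_1/R},\qquad w=v-\Theta u_e .$$

Let $q_\sigma$ be the centered Gaussian density on $\R^n$ with covariance matrix $\sigma^2\mathrm{Id}$, and let $T_\sigma$ be convolution with $q_\sigma$ in $x$. By scaling, $K=\int_0^\infty q_\sigma\,d\nu(\sigma)$ with $d\nu=c_{n,s}\,\sigma^{-1-2s}d\sigma$. Hence $(-\Delta)^s=\int_0^\infty(\mathrm{Id}-T_\sigma)\,d\nu$. Since $\Theta$ does not depend on $t$,
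\begin{equation}\label{comm}
Lw=Vw+\int_0^\infty\big(T_\sigma(\Theta u_e)-\Theta\,T_\sigma u_e\big)\,d\nu(\sigma).
\end{equation}
We use this identity only for $x_1>8$, where the estimates below show that the integral converges absolutely and locally uniformly. The variable $t$ is now fixed and omitted.

Completing the square gives
$$T_\sigma(\Theta u_e)(x)=e^{\sigma^2/2R^2}\,\Theta(x)\,T_\sigma u_e\Big(x-\frac{\sigma^2}{R}e_1\Big).$$
Moreover $\partial_{x_1}T_\sigma u_e=\partial_eT_\sigma v$. With $m_\sigma=1-e^{-\sigma^2/2R^2}$, it follows that
\begin{equation}\label{key}
T_\sigma(\Theta u_e)-\Theta\,T_\sigma u_e=m_\sigma T_\sigma(v-w)-E_\sigma,
\end{equation}
where
$$E_\sigma(x)=\Theta(x)\int_0^{\sigma^2/R}\partial_eT_\sigma v(x-\eta e_1)\,d\eta .$$
The point is that the error $E_\sigma$ involves only the nonnegative function $v$.

Define $\K=\int_0^\infty m_\sigma T_\sigma\,d\nu$. This is convolution with an even integrable kernel $K_R$, and $0\le K_R\le K$. We have $m_\sigma\asymp\min\{1,\sigma^2/R^2\}$ and $\int_1^\infty q_\sigma\,d\nu\asymp\omega$. Therefore
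\begin{equation}\label{gain}
\K v\ge cR^{-2}\A v .
\end{equation}
We claim that, with $C$ independent of $R$ and $\kappa$,
\begin{equation}\label{err}
\int_0^\infty|E_\sigma(x)|\,d\nu(\sigma)\le C\kappa R\;\K v(x)\qquad\text{for }x_1>8 .
\end{equation}

\emph{Case 1: $\sigma\le1$.} Here $\eta\le1$. We have $\int\nabla q_\sigma=0$, and $|\nabla q_\sigma(y)|\le C\omega(y)$ for $|y|\ge1$. So \eqref{holv} gives $|\partial_eT_\sigma v(x-\eta e_1)|\le C\sigma^{\gamma-1}\A v(x)$. Hence $|E_\sigma|\le C\kappa R^{-1}\sigma^{1+\gamma}\A v$. Since $1+\gamma>2s$, this range contributes at most $C\kappa R^{-1}\A v$, which is at most $C\kappa R\,\K v$ by \eqref{gain}.

\emph{Case 2: $1\le\sigma\le R$.} Here $\eta\le\sigma$, so $|\nabla q_\sigma(y-\eta e_1)|\le C\sigma^{-1}q_{2\sigma}(y)$. Thus
$$|E_\sigma|\le C\,\frac{\kappa\sigma}R\,T_{2\sigma}v\le C\kappa R\,\frac{\sigma^2}{R^2}\,T_{2\sigma}v\le C\kappa R\,m_{2\sigma}T_{2\sigma}v .$$
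By the homogeneity of $\nu$, this range also contributes at most $C\kappa R\,\K v$.

\emph{Case 3: $\sigma\ge R$.} Here we use that $v$ vanishes outside the half space. Let $N=1+x_1/R$. If $y_1>0$, then $x_1-y_1\le N\sigma$, and so
\begin{align*}
\int_0^\infty|\partial_eq_\sigma(x-y-\eta e_1)|\,d\eta&\le\frac C{\sigma^{n}}\exp\Big(-\frac{|x'-y'|^2+((y_1-x_1)^+)^2}{4\sigma^2}\Big)\\
&\le CN^nq_{2N\sigma}(x-y).
\end{align*}
Hence $|E_\sigma(x)|\le C\kappa e^{-x_1/R}N^nT_{2N\sigma}v(x)$. After the substitution $\sigma'=2N\sigma$, this range contributes at most
$$C\kappa\,e^{-x_1/R}N^{n+2s}\int_R^\infty T_{\sigma'}v(x)\,d\nu(\sigma')\le C\kappa\,\K v(x).$$

This proves \eqref{err}. By \eqref{comm}, \eqref{key}, \eqref{err} and \eqref{rough}, there is $\eps_0>0$, independent of $R$, such that for $\kappa\le\eps_0/R$,
\begin{equation}\label{ineq}
Lw+\K w\ge Vw+\tfrac12\K v\quad\text{for }x_1>8,\qquad \Theta|u_e|\le\tfrac12v\quad\text{for }x_1\le9 .
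\end{equation}

\medskip
\noindent\textbf{Step 4.} \emph{Increasing $\kappa$.}

Fix $R\ge1$. By \eqref{rough}, $w\ge0$ everywhere if $\kappa$ is small enough, depending on $R$. Let $\kappa$ be the largest number in $(0,\eps_0/R]$ for which $w\ge0$, and suppose that $\kappa<\eps_0/R$. For $0<\eps<\frac14$ put
$$W=w-\eps v=(1-\eps)v-\Theta u_e .$$
This function is admissible. By \eqref{ineq} it is nonnegative for $x_1\le9$, so $W^-$ is continuous.

Let $L'=L+\K-\|K_R\|_{L^1}$, which is the operator with spatial kernel $K-K_R\ge0$. In $\{W<0\}$, \eqref{ineq} gives
$$L'W\ge\big(V-\|K_R\|_{L^1}\big)W+\big(\tfrac12-\eps\big)\K v\ge-\Lambda|W|+\tfrac14\K v .$$
On this set $|W|\le\eps v$, because $w\ge0$. By \eqref{gain} and \eqref{holv},
$$\K v\ge cR^{-2}v\ge cR^{-2}\eps^{-1}|W| .$$
So $L'W\ge|W|$ in $\{W<0\}$ for all small $\eps$, and Theorem \ref{MP} gives $W\ge0$. This says that $\kappa$ may be replaced by $\kappa/(1-\eps)$, a contradiction.

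We have proved that $\eps_0R^{-1}e^{-x_1/R}u_e\le v$ for all $R\ge1$ and all unit vectors $e\perp e_1$. At a given point, choose $R=1+x_1$. This yields \eqref{cone}.
\end{proof}

\section{Convergence and entire solutions}\label{S5}

Theorem \ref{T2} reduces the behaviour at $x_1=\infty$ to a fractional ordinary differential equation. From this we show that an entire solution is close to its supremum $\rho$ on large cylinders, and that $\rho\in\Z$. We then show that a solution which is once close to $\rho$ on a large cylinder cannot converge to anything below $\phi_\rho$. Together these two facts leave only one limit profile.

\begin{lemma}\label{ode}
Let $y\ge0$ be a bounded continuous solution of $\partial_t^\alpha y=f(y)$ on $\R$, with $y(0)=\max y=\rho$. Then $f(\rho)=0$, and $y=\rho$ on $(-\infty,0]$.
\end{lemma}

\begin{proof}
This is clear for $\alpha=1$. For $\alpha<1$, put $Y=\rho-y\ge0$ and
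$$A(t)=C_\alpha\int_{-\infty}^0\frac{Y(\tau)}{(t-\tau)^{1+\alpha}}\,d\tau\qquad(t\ge0).$$
Lemma \ref{touch} at $t=0$ gives $0\le A(0)\le f(\rho)$. So it suffices to exclude $f(\rho)>0$.

In that case $A(t)<f(\rho)$ for $t>0$, since $A$ is either zero or strictly decreasing. The continuous function $\tilde Y=Y\mathbf 1_{\{t>0\}}$ satisfies
$$\partial_t^\alpha\tilde Y=A-f(y)\le A-f(\rho)+\Lambda\tilde Y\qquad\text{for }t>0 .$$
Let $\mu^\alpha=\Lambda$. The function $e^{-\mu t}\tilde Y$ attains its maximum over $\R$ at some $t_0>0$. Since $\partial_t^\alpha e^{\mu t}=\Lambda e^{\mu t}$, Lemma \ref{touch} gives $\Lambda\tilde Y(t_0)\le A(t_0)-f(\rho)+\Lambda\tilde Y(t_0)$. This is a contradiction.
\end{proof}

We shall use monotone iteration. Put
$$g(\ell)=f(\ell)+\Lambda\ell,\qquad G=\int_0^\infty e^{-\Lambda r}P_r\,dr .$$
On the range under consideration, $g$ is nonnegative and nondecreasing. For bounded $h$, the function $Gh$ is continuous, vanishes for $x_1\le0$, and solves $(L+\Lambda)Gh=h$ in $\R^n_+\times\R$. By \eqref{dyn}, entire solutions are exactly the bounded nonnegative fixed points of $u\mapsto Gg(u)$.

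Suppose that $\psi=\psi(x_1)\ge0$ is bounded and $Gg(\psi)\le\psi$. The iterates of $\psi$ decrease to a fixed point $\phi\le\psi$ that depends only on $x_1$. It is a viscosity solution by Lemma \ref{touch}, and it is zero or positive by Theorem \ref{T1}. So $\phi=\phi_\rho$ for some $\rho\in\Z$. By monotonicity,
\begin{equation}\label{iter}
0\le b\le\psi\ \text{ and }\ b\le Gg(b)\quad\Longrightarrow\quad b\le\phi .
\end{equation}

\begin{lemma}\label{upper}
Let $U$ be an entire solution and $\rho=\sup U$. Then $\rho\in\Z$ and $U\le\phi_\rho$. Moreover, for any $\ell<\rho$ and $R,T>0$ there is a compact cylinder $\overline{B_R(x^0)}\times[t_0-T,t_0]\subset\R^n_+\times\R$ on which $U>\ell$.
\end{lemma}

\begin{proof}
By \eqref{cone}, $U$ is nondecreasing along any curve on which $x'$ moves with unit speed and $\dot x_1=C(1+x_1)$. Hence
$$U(x_1,x',t)\le U\big((1+x_1)e^{C|x'-y'|}-1,\,y',\,t\big).$$
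So the limit $\bar U$ of $U$ as $x_1\to\infty$ depends only on $t$. By \eqref{equi}, $U(\cdot+ke_1,\cdot)\to\bar U$ locally uniformly. Thus $\partial_t^\alpha\bar U=f(\bar U)$ and $\sup\bar U=\rho$.

Choose $t_j$ with $\bar U(t_j)\to\rho$. A subsequence of $\bar U(\cdot+t_j)$ converges locally uniformly to a function $y$ as in Lemma \ref{ode}. That lemma gives $f(\rho)=0$ and the statement on cylinders.

Since $f(\rho)=0$, we have $Gg(\rho)\le\rho$. Apply \eqref{iter} with $\psi=\rho$ and $b=U$. We get a one-dimensional steady state between $U$ and $\rho$. Its supremum is $\rho$, so $\rho\in\Z$ and it equals $\phi_\rho$.
\end{proof}

For the lower bound we slide compactly supported subsolutions, as in \cite{CS,BDGQ}. Let $\rho\in\Z$ be positive and $j\in\mathbb N$. By \cite[Lemma 2.1]{BDGQ}, there are $R>0$ and $\beta\in C^s(\R^n)$, positive in $B_R$ and zero outside, such that
$$(-\Delta)^s\beta=f(\beta)\ \text{ in }B_R,\qquad \rho-1/j\le\max\beta<\rho .$$
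To withstand the memory term we need a strict subsolution. We get one by using two copies, $b_j=\beta+\beta(\cdot-3Re_1)$. Each copy contributes a negative amount to the fractional Laplacian on the support of the other. So for some $\theta_j>0$,
\begin{equation}\label{strict}
(-\Delta)^sb_j\le f(b_j)-\theta_j\quad\text{in }\{b_j>0\}.
\end{equation}
By a \emph{$j$-barrier} we mean a translate of $b_j$ whose support lies in $\R^n_+$.

\begin{lemma}\label{lower}
Let $\rho\in\Z$ be positive.
\begin{enumerate}
\item[(i)] For each $j$ there is $T_j>0$ with the following property. Let $u\ge0$ be bounded and continuous on $\R^{n+1}$, with $Lu\ge f(u)$ in $\R^n_+\times(t_0,\infty)$. If $u$ lies above a $j$-barrier $b$ for $t_0-T_j\le t\le t_0$, then $u\ge b$ for all $t\ge t_0$.
\item[(ii)] Let $U$ be an entire solution. Suppose that for every $j$ there is a $j$-barrier that lies below $U$ at all times. Then $U\ge\phi_\rho$.
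\end{enumerate}
\end{lemma}

\begin{proof}
We take $\Lambda$ to be a Lipschitz constant of $f$ on an interval that also contains $[0,\rho]$.

(i) Let $W=b-u$ and $\mu^\alpha=\Lambda$. If the claim fails, then $e^{-\mu t}W$ attains a positive maximum over $\{t\ge t_0-T_j\}$. It does so at a point $z_1=(x,t_1)$ with $t_1>t_0$ and $b(x)>0$. Near $z_1$, \eqref{strict} gives $LW\le\Lambda W-\theta_j$.

On the other hand, $W(\cdot,t_1)\le W(z_1)$. Also $W(x,\tau)\le W(z_1)e^{\mu(\tau-t_1)}$ for $\tau\ge t_0-T_j$, and $W\le\rho$ at earlier times. Lemma \ref{touch} therefore yields
$$\Lambda W(z_1)-C\rho\,T_j^{-\alpha}\le\Lambda W(z_1)-\theta_j ,$$
where $C$ depends only on $\alpha$. This is false if $T_j$ is large.

(ii) Suppose that $U\ge b$ for a $j$-barrier $b$. Let $\tilde b$ be a translate of $b$ in the $x'$ directions with $\|\tilde b-b\|_\infty\le\theta_j/(2\Lambda)$. Where $W=U-\tilde b$ is negative, we have $|W|\le\theta_j/(2\Lambda)$, and so
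$$LW\ge\theta_j-\Lambda|W|\ge\Lambda|W| .$$
By Theorem \ref{MP}, $U\ge\tilde b$. Repeating this step, we find that $U$ lies above all translates of $b$ in the $x'$ directions.

Hence $\psi(x_1)=\min\{\rho,\inf_{x',t}U(x_1,x',t)\}$ satisfies $\psi\ge b$. The function $Gg(\psi)$ depends only on $x_1$ and lies below both $U$ and $\rho$. So $Gg(\psi)\le\psi$. Theorem \ref{MP}, applied to $Gg(b)-b$, shows that $b\le Gg(b)$. By \eqref{iter}, the steady state $\phi$ obtained from $\psi$ satisfies $b\le\phi\le\psi$. Since $\phi$ does not depend on $j$, its supremum is $\rho$. Thus $\phi_\rho=\phi\le U$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{T3}]
Let $\eta(t)$ be smooth and nondecreasing, equal to $0$ for $t\le1$ and to $1$ for $t\ge2$. Then $\tilde u=\eta u$ is continuous on $\R^{n+1}$. In $\R^n_+\times\R$ we have
$$L\tilde u=\eta f(u)+C_\alpha\int_{-\infty}^t\frac{(\eta(t)-\eta(\tau))\,u(x,\tau)}{(t-\tau)^{1+\alpha}}\,d\tau ,$$
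with the last term replaced by $\eta'u$ if $\alpha=1$. So $L\tilde u$ is bounded, and $L\tilde u\ge f(\tilde u)$ for $t>2$.

By \eqref{equi}, every sequence $t_k\to+\infty$ has a subsequence along which $u(\cdot,\cdot+t_k)$ converges locally uniformly. Let $\Omega$ be the set of these limits. By dominated convergence in the distributional equation, they are entire solutions.

Let $U,U'\in\Omega$ and $\rho=\sup U$. By Lemma \ref{upper}, $\rho\in\Z$ and $U\le\phi_\rho$. We claim that
\begin{equation}\label{claim}
U'\ge\phi_\rho .
\end{equation}
We may assume $\rho>0$. Fix $j$. By Lemma \ref{upper}, $U>\max b_j$ on a compact cylinder of duration $T_j$ whose base contains the support of a $j$-barrier $b$. The same inequality holds for $\tilde u(\cdot,\cdot+t_k)$ when $k$ is large, where $t_k$ is the sequence defining $U$. By Lemma \ref{lower}(i), $u\ge b$ for all large $t$. Hence $U'\ge b$ at all times. As $j$ is arbitrary, Lemma \ref{lower}(ii) gives \eqref{claim}.

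Taking $U'=U$ in \eqref{claim} shows that $U=\phi_\rho$. Then \eqref{claim} says that $U'\ge U$ for any two elements of $\Omega$. So $\Omega=\{\phi_\rho\}$, which proves the theorem.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{T4}]
Let $\rho_+=\sup u$. By Lemma \ref{upper}, $\rho_+\in\Z$ and $u\le\phi_{\rho_+}$. If $\rho_+>0$, then by Lemmas \ref{upper} and \ref{lower}(i), $u$ eventually stays above some $j$-barrier for this level, for every $j$. By Lemma \ref{lower}(ii), every limit of time translates as $t\to+\infty$ lies above $\phi_{\rho_+}$. So $u(\cdot,t)\to\phi_{\rho_+}$.

Next, let $U$ be a limit of $u(\cdot,\cdot+t_k)$ with $t_k\to-\infty$, and let $\rho_-=\sup U$. Then $\rho_-\in\Z$ and $U\le\phi_{\rho_-}$. Suppose that $\rho_->0$. As in the previous proof, for each $j$ there are a $j$-barrier $b$ for this level and a number $t_0$ such that $u\ge b$ for $t\ge t_k+t_0$, for all large $k$. So $u\ge b$ at all times, and Lemma \ref{lower}(ii) gives $u\ge\phi_{\rho_-}$. This inequality is trivial if $\rho_-=0$. It follows that $U=\phi_{\rho_-}$, and that every other backward limit lies above $U$. By symmetry, all backward limits coincide.

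It remains to construct the connections. Let $\rho_-<\rho_+$ be consecutive in $\Z$, and write $\phi_\pm=\phi_{\rho_\pm}$. Take $\Lambda$ to be a Lipschitz constant of $f$ on $[0,\rho_+]$. By \eqref{iter} with $\psi=\rho_+$, we have $\phi_-\le\phi_+$. Put
$$\psi_k=\max\{\phi_-,\ \phi_+(\cdot-k)\}\le\phi_+ .$$
By Theorem \ref{MP}, $\phi_+(\cdot-k)\le Gg(\phi_+(\cdot-k))$, and so $\psi_k\le Gg(\psi_k)$. Monotone iteration from $\psi_k$ produces $u_k$ with
$$u_k=Gg\big(\mathbf 1_{\{t\le0\}}\psi_k+\mathbf 1_{\{t>0\}}u_k\big),\qquad \psi_k\le u_k\le\phi_+ .$$
Each $u_k$ solves \eqref{P} for $t>0$. By Theorem \ref{T3}, it converges to $\phi_+$ as $t\to+\infty$.

The $u_k$ are equicontinuous by \eqref{equi}. If $u_\infty$ is a limit point as $k\to\infty$, then $W=u_\infty-\phi_-$ satisfies $0\le W\le2\Lambda\,G(\mathbf 1_{\{t>0\}}W)$. In particular $W=0$ for $t\le0$. Since $Ge^{\mu t}\le e^{\mu t}/(\Lambda+\mu^\alpha)$, the choice $\mu^\alpha>\Lambda$ gives $\sup e^{-\mu t}W=0$. Thus $u_k\to\phi_-$ locally uniformly.

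Fix $x^0$ with $\phi_-(x^0_1)<\phi_+(x_1^0)$. There are times $t_k\to\infty$ at which $u_k(x^0,t_k)$ equals the average of these two values. Any limit of $u_k(\cdot,\cdot+t_k)$ is an entire solution between $\phi_-$ and $\phi_+$ that differs from both. No other $\phi_\rho$ lies between them. By the first part of the theorem, this solution connects $\phi_-$ to $\phi_+$.
\end{proof}

\section{Appendix}

The two estimates below are linear and do not depend on the preceding results.

\begin{lemma}\label{int}
Let $0<\gamma<\min\{1,2s\}$ and $\varrho>0$, with all balls centered at $x^0$. Let $w$ be bounded and continuous on $\R^{n+1}$, with $|Lw|\le h$ in $B_{2\varrho}\times\R$, where $h$ is bounded and continuous. Put
$$N(t)=\sup_{0\le r\le2}\A Q_r|w|(x^0,t).$$
With constants depending also on $\gamma$ and $\varrho$, the following hold.
\begin{enumerate}
\item[(i)] $\|w(\cdot,t)\|_{C^\gamma(B_\varrho)}\le CN(t)+C\sup\{Q_rh(y,t):\ 0\le r\le1,\ y\in B_{2\varrho}\}$.
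\item[(ii)] If $w\ge0$ and $|Lw|\le\Lambda w$ in $B_{4\varrho}\times\R$, then $\|w(\cdot,t)\|_{C^\gamma(B_\varrho)}\le CN(t)$.
\item[(iii)] On $B_{\varrho/2}\times\R$, $w$ has a modulus of continuity that depends only on $n,s,\alpha,\varrho$ and upper bounds for $N$ and $h$.
\end{enumerate}
\end{lemma}

\begin{proof}
By mollification we may assume that $w$ is smooth with bounded derivatives. Take cut-off functions $\zeta\in C_0^\infty(B_{2\varrho})$, equal to $1$ on $B_{3\varrho/2}$, and $\chi(r)$, equal to $1$ near $r=0$ and to $0$ near $r=1$. Both take values in $[0,1]$. For $x\in B_\varrho$ put
$$\psi=\chi(r)\zeta(y)\,p_r(x-y),\qquad \mathcal E=\big(\partial_r+(-\Delta_y)^s\big)\psi .$$
Then
$$\mathcal E=\chi'\zeta p_r-\chi\,(1-\zeta)\,\partial_rp_r-\chi\,(-\Delta_y)^s\big((1-\zeta)p_r\big).$$
None of these terms sees the singularity of $p_r(x-y)$ at $r=0$, $y=x$. Away from it, the derivatives involved are $O(\omega(x-y))$ for $r\le1$. Hence $|\mathcal E|+|\nabla_x\mathcal E|\le C\omega(x^0-y)$.

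Now differentiate $e^{\mu r}\int\psi\,Q_rw\,dy$ in $r$, use $\frac d{dr}Q_rw=-Q_r\partial_t^\alpha w$, and integrate over $(0,1)$. This gives
\begin{equation}\label{rep}
w(x,t)=\int_0^1e^{\mu r}\int_{\R^n}\Big(\psi\;Q_r(L-\mu)w-\mathcal E\;Q_rw\Big)(y,t)\,dy\,dr .
\end{equation}

For (i), take $\mu=0$. Use $\|p_r(\cdot+\xi)-p_r\|_{L^1}\le C|\xi|^\gamma r^{-\gamma/2s}$, which is integrable in $r$ over $(0,1)$.

For (ii), take $\mu=\Lambda$, so that the first term in \eqref{rep} is nonpositive. Apply \eqref{rep} to $Q_rw$ with $2\varrho$ in place of $\varrho$. We get $Q_rw(\cdot,t)\le CN(t)$ in $B_{2\varrho}$ for $r\le1$. Then use (i) with $h=\Lambda w$.

For (iii), let $\zeta_0\in C_0^\infty(B_\varrho)$ and $Y(t)=\int\zeta_0w\,dx$. Both $Y$ and $\partial_t^\alpha Y$ are bounded in terms of $\zeta_0$, $N$ and $h$. Moreover,
$$Y=\int_0^\infty e^{-r}Q_r(Y+\partial_t^\alpha Y)\,dr$$
is the convolution of a bounded function with a fixed integrable function. So $Y$ is uniformly continuous, with a controlled modulus. Taking $\zeta_0$ to be an approximate identity and using (i) gives the claim.
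\end{proof}

\begin{lemma}\label{hor}
Let $r>0$, and let $|\xi|\le1$ with $\xi_1=0$. For every bounded $\varphi\ge0$,
$$|p_r^+\varphi(x+\xi)-p_r^+\varphi(x)|\le C_r|\xi|\;p_r^+\varphi(x).$$
\end{lemma}

\begin{proof}
The process $X$ is a Brownian motion run with an independent clock. The exit time from $\R^n_+$ depends only on the clock and on the first coordinate. Conditionally on these, the other coordinates of $X_r$ are Gaussian. Differentiating this Gaussian in $x'$, and dropping the condition of survival, gives
$$|\nabla_{x'}p_r^+(x,y)|\le|\nabla_{x'}p_r(x-y)|\le C_r\,\omega(x-y).$$
Thus $|D_\xi p_r^+\varphi|\le C_r|\xi|\,\A\varphi$, where $D_\xi\varphi=\varphi(\cdot+\xi)-\varphi$. The operator $D_\xi$ commutes with $p_r^+$. By \eqref{hk1} and $\omega*\omega\le C\omega$,
\[|D_\xi p_r^+\varphi|=\big|p^+_{r/3}\,D_\xi p^+_{r/3}\,p^+_{r/3}\varphi\big|\le C_r|\xi|\,\delta\,\A^3(\delta\varphi)\le C_r|\xi|\,p_r^+\varphi .\qedhere\]
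\end{proof}

\end{document}
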